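\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand\div{\operatorname{div}}
\newcommand\supp{\operatorname{supp}}
\newcommand\R{\mathbb R}
\newcommand\av[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Density of smooth divergence-free fields]{Density of smooth divergence-free fields on arbitrary bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every bounded open set in $\R^n$, $n\ge2$, each divergence-free field in $H^1_0$ is an $H^1$-limit of smooth, compactly supported, divergence-free fields. This answers a question going back to Lions and Heywood, and it gives uniqueness for the Stokes problem with no assumption on the boundary. The result extends to open sets of at most quadratic volume growth, in particular to all open subsets of the plane. The proof uses a modified Poincar\'e operator, which splits a pressure into a square-integrable part and a piecewise constant part.
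\end{abstract}
\maketitle

\section{Introduction}

In this paper, we show that the two classical spaces of incompressible velocity fields coincide on every bounded domain. For an open set $\Omega\subset\R^n$, $n\ge2$, let
\[
\mathcal V(\Omega)=\{\varphi\in C_c^\infty(\Omega)^n:\div\varphi=0\},\qquad
\widehat V(\Omega)=\{u\in H^1_0(\Omega)^n:\div u=0\},
\]
and let $V(\Omega)$ be the closure of $\mathcal V(\Omega)$ in $H^1_0(\Omega)^n$. The question is whether $V(\Omega)=\widehat V(\Omega)$, that is, whether the complex
\begin{equation}\label{complex}
0\longrightarrow V(\Omega)\xrightarrow{\ \subset\ }H^1_0(\Omega)^n\xrightarrow{\ \div\ }L^2(\Omega)
\end{equation}
is exact. On a bounded domain, any element of $\widehat V$ orthogonal to $V$ in the Dirichlet inner product is a finite-energy Stokes flow with no force and no slip. Exactness of \eqref{complex} is therefore equivalent to uniqueness for the Stokes problem.

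The question arises in the book of Lions \cite{Lions}. Heywood \cite{Heywood} showed that the two spaces can differ on unbounded domains, and Ladyzhenskaya and Solonnikov \cite{LS} studied the problem for domains with outlets to infinity. Equality holds on bounded Lipschitz domains \cite{Temam,Bogovskii}; see \cite[Section III.4]{Galdi} for a survey. The usual proof shows that a function whose gradient is in $H^{-1}$ belongs to $L^2(\Omega)$. This remains true on John domains \cite{ADM}, but it fails already for an outward cusp. In the plane one can work with stream functions. \v Sver\'ak \cite{Sverak} proved equality when the complement has finitely many components. Del Nin and Wu \cite{DW} allow the complement to be a finite disjoint union of closed sets, each connected or Ahlfors regular of dimension less than two. To our knowledge, the case of a general bounded domain has remained open in every dimension, including $n=2$ and $n=3$.

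Our splitting of the pressure resembles a construction from finite element complexes. Hu, Zhang and Zhang \cite{HZZ} split a local space into a gradient part and the image of a Poincar\'e operator. They then correct this operator by an element of the kernel, so that only one constant is left on each edge. We take a pressure gradient $f=\nabla p$ and write
\begin{equation}\label{split}
f=\nabla(\widetilde{\mathfrak p}f)+\nabla\bar p,\qquad \widetilde{\mathfrak p}f=p-\bar p .
\end{equation}
Here $\bar p$ is constant on each cell of a partition. The first term has a potential in $L^2$, and the second consists of one constant jump on each interface. Bounds for both terms survive when $p$ is truncated, and this is what proves exactness.

Two difficulties arise on a rough domain. There is no mesh, so the cells must be built from the geometry of the complement. Moreover, the usual Poincar\'e operators integrate along segments, and their theory is set on star-shaped or Lipschitz domains \cite{CM,Licht}. Our cells may be perforated by an arbitrary set of small capacity. We replace the segments by the field $w_1\nabla w_2-w_2\nabla w_1$, where $w_1$ and $w_2$ are Green potentials. This field vanishes on the obstacles, and we control its curl by the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, in the form given in \cite{CJK}.

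We obtain three results.
\begin{enumerate}
\item On every open set, composing $p$ with a $1$-Lipschitz function increases the negative norm of $\nabla p$ by at most a factor depending only on $n$ (Theorem \ref{thm:trunc}).
\item We have $V(\Omega)=\widehat V(\Omega)$ for every bounded open set, and more generally whenever
\begin{equation}\label{growth}
\liminf_{R\to\infty}R^{-2}\,|\Omega\cap B(0,R)|<\infty
\end{equation}
(Theorem \ref{thm:main}). The exponent $2$ cannot be increased when $n\ge3$.
\item On every bounded open set the Stokes problem has a unique velocity, and interior approximation and penalization both converge to it (Corollary \ref{cor:stokes}).
\end{enumerate}

Section 2 fixes notation and states the known results that we use. Section 3 contains the estimates on a single cube. In Section 4 we construct the cells and the splitting \eqref{split}. The density theorem is proved in Section 5 and applied to the Stokes problem in Section 6. Section 7 concludes.

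\section{Preliminaries}

Throughout, $C$ and $c$ are positive constants that depend only on $n$. We write $\|\cdot\|$ for the $L^2$ norm and $\av{g}{B}$ for the mean of $g$ over $B$. Functions in $H^1_0(D)$ are extended by zero. For a bounded open set $D$, we let $G_Df\in H^1_0(D)$ be the solution of $-\Delta w=f$ in $D$. We use $(\nabla\varphi)_{ik}=\partial_k\varphi_i$ and take the divergence of a matrix by rows. The uncentered maximal operator over balls is denoted by $M$.

Dyadic cubes are half-open. A cube $Q$ has center $x_Q$, side $\ell(Q)$, parent $\widehat Q$ and concentric triple $3Q$. A family $\mathcal S$ of dyadic cubes is \emph{Carleson} if $\sum_{Q\in\mathcal S,\,Q\subset R}|Q|\le C|R|$ for every dyadic cube $R$. We put
\[
r_Q=4\sqrt n\,\ell(Q),\qquad B_Q=B(x_Q,r_Q),\qquad B_Q^*=B(x_Q,2r_Q).
\]
Then $3Q\subset B(x_Q,r_Q/2)$, and
\begin{equation}\label{nested}
B_R^*\subset B(x_Q,\tfrac98r_Q)\qquad\text{for every dyadic }R\subsetneq Q .
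\end{equation}

We use the following three known results.

\smallskip\noindent
\emph{De Rham's theorem} \cite[Lemma II.2.2.1]{Sohr}. If $f\in H^{-1}(\Omega)^n$ vanishes on $\mathcal V(\Omega)$, then $f=\nabla p$ for some $p\in L^2_{\rm loc}(\Omega)$.

\smallskip\noindent
\emph{The monotonicity estimate} \cite[Theorem 1.3 and Remark 1.5]{CJK}. Let $u_\pm\ge0$ be continuous on $B(0,2)$, with $u_+u_-=0$ and $\Delta u_\pm\ge-1$ in the sense of distributions. Then, for $0<\rho\le1$,
\begin{equation}\label{cjk}
\frac1{\rho^4}\int_{B(0,\rho)}\frac{|\nabla u_+|^2}{|x|^{n-2}}\int_{B(0,\rho)}\frac{|\nabla u_-|^2}{|x|^{n-2}}
\le C\Big(1+\int_{B(0,2)}(u_+^2+u_-^2)\Big)^2 .
\end{equation}

\smallskip\noindent
\emph{The Carleson embedding.} If $\mathcal S$ is Carleson, $g\in L^2(\R^n)$ and $b_Q\ge0$, then
\begin{equation}\label{carleson}
\sum_{Q\in\mathcal S}|Q|\,\av{|g|}{B_Q^*}^2\le C\|g\|^2,\qquad
\Big\|\sum_{Q\in\mathcal S}b_Q1_Q\Big\|^2\le C\sum_{Q\in\mathcal S}|Q|\,b_Q^2 .
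\end{equation}
The first inequality follows from $\av{|g|}{B_Q^*}\le\inf_QMg$, the layer-cake formula and the maximal theorem. The second follows from the first by duality.

\smallskip
For $p\in L^2_{\rm loc}(\Omega)$ we define
\[
N_\Omega(p)=\sup\Big\{\int p\div\varphi:\ \varphi\in C_c^\infty(\Omega)^n,\ \|\nabla\varphi\|\le1\Big\}.
\]
The next lemma reduces the study of $N_\Omega$ to harmonic pressures.

\begin{lemma}\label{lem:skew}
If $N_\Omega(p)<\infty$, then there are $p_0\in L^2(\R^n)$ and a skew-symmetric matrix field $\omega\in L^2(\R^n)^{n\times n}$ such that
\[
\nabla(p-p_0)=\div\omega\ \text{ in }\Omega,\qquad\|p_0\|+\|\omega\|\le CN_\Omega(p).
\]
The function $p-p_0$ is harmonic in $\Omega$.
\end{lemma}

\begin{proof}
By the Riesz representation theorem, $\nabla p=\div F$ in $\Omega$ for some $F\in L^2(\R^n)^{n\times n}$ with $\|F\|=N_\Omega(p)$. Let $b(\xi)=\widehat F(\xi)\xi$, where the hat denotes the Fourier transform, and set
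\[
\widehat p_0=\frac{b\cdot\xi}{|\xi|^2},\qquad\widehat\omega=\frac{b\,\xi^T-\xi\,b^T}{|\xi|^2}.
\]
Then $\widehat F\xi=\widehat p_0\,\xi+\widehat\omega\,\xi$, so $\div F=\nabla p_0+\div\omega$. The bound follows from Plancherel's theorem. Finally, $\div\div\omega=0$ because $\omega$ is skew-symmetric.
\end{proof}

In Sections 3 and 4 we work in the following setting. The set $U$ is the interior of a finite union of closed dyadic cubes of equal size. Its complement $K=\R^n\setminus U$ is also a union of closed cubes. The function $p$ is bounded and continuous on $U$, and we put $p=0$ on $K$. The field $\omega\in L^2(\R^n)^{n\times n}$ is skew-symmetric, and
\begin{equation}\label{eq:p}
\int p\div\varphi=\int\omega:\nabla\varphi\qquad\text{for all }\varphi\in H^1_0(U)^n .
\end{equation}
No constant will depend on $U$ or on $\sup|p|$.

\section{Local Poincar\'e operators and local estimates}

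\subsection{Thin and thick cubes}
We measure the size of $K$ near a cube by its effect on the torsion function. Let
\[
t_Q=G_{B_Q^*}1=\frac{(4r_Q^2-|x-x_Q|^2)_+}{2n},\qquad\tau_Q=G_{U\cap B_Q^*}1,\qquad h_Q=t_Q-\tau_Q .
\]
The set $U\cap B_Q^*$ satisfies the exterior cone condition, so these functions are continuous on $\R^n$. We have $0\le\tau_Q\le t_Q\le r_Q^2$ and $-\Delta\tau_Q\le1$ in $\R^n$. The function $h_Q$ is superharmonic in $B_Q^*$, harmonic in $U\cap B_Q^*$, and equal to $t_Q$ on $K$. We define
\[
a_Q=r_Q^{-2}\av{h_Q}{B_Q^*},\qquad W_Q=\tau_Q^{1/2}/r_Q .
\]
Then $0\le a_Q\le a_*:=4/(n(n+2))\le\frac12$. If $B_Q^*\subset U$, then $a_Q=0$. Since $\int\tau_Q\le\int G_U1$, we have $a_Q\to a_*$ uniformly as $\ell(Q)\to\infty$. Also $\int\nabla\tau_Q\cdot\nabla h_Q=0$, and hence
\begin{equation}\label{energy}
\|\nabla h_Q\|^2=\int h_Q=a_Q\,r_Q^2\,|B_Q^*| .
\end{equation}

\begin{lemma}\label{lem:compare}
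Let $v\ge0$ be continuous on $\overline{B_R^*}$ and superharmonic in $B_R^*$, with $v\ge1$ on $K\cap\overline{B_R^*}$. Then $\av{v}{B_R^*}\ge a_R$.
\end{lemma}

\begin{proof}
The function $h_R/r_R^2$ is at most $1$, is harmonic in $U\cap B_R^*$ and vanishes on $\partial B_R^*$. The maximum principle gives $v\ge h_R/r_R^2$.
\end{proof}

All our local estimates will be expressed through the quantity
\[
[g]_Q=\av{|g|}{B_Q^*}+\big(a_Q\av{|g|^2W_Q}{B_Q^*}\big)^{1/2}.
\]
The following lemma allows us to sum them. Its proof is a version of Maz'ya's quantitative Wiener estimate \cite{Mazya63}.

\begin{lemma}\label{lem:sum}
If $\mathcal S$ is Carleson and $g\in L^2(\R^n)$, then $\sum_{Q\in\mathcal S}|Q|\,[g]_Q^2\le C\|g\|^2$.
\end{lemma}

\begin{proof}
By \eqref{carleson}, it is enough to prove that for every $x$
\begin{equation}\label{wiener}
\sum_{Q:\ x\in B_Q^*}a_QW_Q(x)\le C .
\end{equation}
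Fix $x$. For $k\in\mathbb Z$, put $\rho_k=4\sqrt n\,2^{-k}$ and
\[
\alpha_k=\max\{a_R:\ \ell(R)=2^{-k},\ x\in B_R^*\},\qquad s_k=\sum_{i\ge k}\alpha_i .
\]
Let $\ell(Q)=2^{-j}$, and let $m_k$ be the maximum of $\tau_Q$ on $\overline{B(x,\rho_k)}$. The function
\[
v(y)=m_{k-3}-\tau_Q(y)+\frac{64\rho_k^2-|y-x|^2}{2n}
\]
is nonnegative and superharmonic in $B(x,8\rho_k)$, and $v\ge m_{k-3}$ at the points of $K$ in this ball. Let $R$ be a cube that attains $\alpha_k$. If $|y-x|\le\rho_k$, then $B_R^*\subset B(y,5\rho_k)\subset B(x,6\rho_k)$. The mean value inequality and Lemma \ref{lem:compare} give
\[
v(y)\ge c_1\av{v}{B_R^*}\ge c_1\alpha_km_{k-3},\qquad c_1=(2/5)^n .
\]
Hence $m_k\le(1-c_1\alpha_k)m_{k-3}+16\rho_k^2$. Since $c_1\alpha_k\le\frac12$ and $\rho_{k-3}^2=64\rho_k^2$, we obtain
\[
m_k+\rho_k^2\le(1-c_1\alpha_k)\,(m_{k-3}+\rho_{k-3}^2).
\]
We iterate this inequality starting from each of $k=j,j+1,j+2$, where $m_k+\rho_k^2\le2r_Q^2$, and take the geometric mean of the three results. This gives $\tau_Q(x)\le2r_Q^2e^{-c_1s_{j+3}/3}$, and so $W_Q(x)\le Ce^{-cs_j}$. In particular, $W_Q(x)=0$ if $s_j=\infty$. At most $C$ cubes of each size have $x\in B_Q^*$. The sum in \eqref{wiener} is therefore bounded by
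\[
C\sum_{j:\ s_j<\infty}(s_j-s_{j+1})e^{-cs_j}\le C\int_0^\infty e^{-cs}\,ds .\qedhere
\]
\end{proof}

\subsection{A Poincar\'e operator that avoids the obstacles}
Let $w_i=G_Df_i$ for $i=1,2$, and consider the field
\begin{equation}\label{current}
J=w_1\nabla w_2-w_2\nabla w_1,\qquad\div J=f_1w_2-f_2w_1\ \text{ in }D .
\end{equation}
For $f_i\ge0$, the densities $f_1w_2$ and $f_2w_1$ have the same mass. Formally,
\[
\int p\,f_2w_1-\int p\,f_1w_2=\int J\cdot\nabla p .
\]
This is an averaged form of the null-homotopy identity $p(x)-p(a)=\int_0^1\nabla p(a+t(x-a))\cdot(x-a)\,dt$. The segment from $a$ to $x$ has been replaced by a flow that stays in $D$. The main point is that the right-hand side can be estimated independently of the shape of $D$.

\begin{lemma}\label{lem:current}
Let $D\subset U$ be an open subset of a ball of radius $r$. Let $|f_1|,|f_2|\le1$ and $w_i=G_Df_i$. Then
\[
\Big|\int_Dp\,(f_1w_2-f_2w_1)\Big|\le Cr\int_D|\omega|\,(|\nabla w_1|+|\nabla w_2|).
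\]
\end{lemma}

\begin{proof}
If smooth open sets $D_k$ increase to $D$, then $G_{D_k}f_i\to w_i$ in $H^1_0(D)$. Since $p$ is bounded, we may assume that $D$ is smooth. Then $w_i\in H^2(D)\cap C^1(\overline D)$, and the field \eqref{current} belongs to $H^1_0(D)^n$. By \eqref{eq:p} and the skew-symmetry of $\omega$,
\begin{equation}\label{jacobian}
\int_Dp\,(f_1w_2-f_2w_1)=\int_D\sum_{i,k}\omega_{ik}\,(\partial_kw_1\,\partial_iw_2-\partial_iw_1\,\partial_kw_2).
\end{equation}
It remains to show that
\begin{equation}\label{wedge}
|\nabla w_1\wedge\nabla w_2|\le Cr\,(|\nabla w_1|+|\nabla w_2|)\quad\text{in }D .
\end{equation}

Fix $y\in D$. Choose constants $\alpha,\beta$ with $\alpha^2+\beta^2=1$ such that $u=\alpha w_1+\beta w_2$ vanishes at $y$. The positive and negative parts $u_\pm$ are continuous on $\R^n$ and bounded by $r^2$. They satisfy $\Delta u_\pm\ge-2$ on the open sets where they are positive, and hence on all of $\R^n$. We may therefore apply \eqref{cjk} to $u_\pm(y+r\,\cdot)/(2r^2)$, and its right-hand side is at most $C$. Since $u$ is $C^1$ near $y$ and $u(y)=0$, the left-hand side tends to $c\,r^{-4}|\nabla u(y)|^4$ as $\rho\to0$. Thus
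\[
|\nabla u(y)|\le Cr .
\]
Finally, $\nabla w_1\wedge\nabla w_2=\nabla u\wedge\nabla(-\beta w_1+\alpha w_2)$, which proves \eqref{wedge} at $y$.
\end{proof}

\begin{remark}
Bounding a gradient on the nodal set by the monotonicity formula is a familiar step in free boundary problems and shape optimization \cite{ACF,BHP}. Here it is applied to a linear combination that depends on the point. This turns the quadratic expression in \eqref{jacobian} into one of linear growth, which can be paired with $\omega\in L^2$.
\end{remark}

For each dyadic cube $Q$ we fix a median $c_Q$ of $p$ on $Q$. Thus each of the sets $\{p\ge c_Q\}$ and $\{p\le c_Q\}$ contains at least half of $Q$.

\begin{lemma}\label{lem:thin}
There are $\gamma\in(0,a_*)$ and $C_0$, depending only on $n$, with the following property. If $a_Q\le\gamma$ and $o_Q:=C_0[\omega]_Q$, then the set
\[
Z_Q=\{x\in3Q:|p(x)-c_Q|>o_Q\}
\]
satisfies $|Z_Q|\le2^{-n-3}|Q|$.
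\end{lemma}

\begin{proof}
We drop the subscript $Q$ from $r,B,B^*,h,t,\tau,a,W$. We first claim that if $E_1,E_2\subset3Q$ and $|E_i|\ge2^{-n-4}|Q|$, then
\begin{equation}\label{gap}
\inf_{E_1}p-\sup_{E_2}p\le C_0[\omega]_Q .
\end{equation}

Let $\kappa=3r^2/(4n)$, so that $t\ge2\kappa$ on $B$, and put $D=B\cap\{h<\kappa\}$. On $D$ we have $\tau>\kappa$. Hence $D\subset U$ and $W\ge c$ on $D$. Let
\[
f_i=1_{E_i},\qquad v_i=G_Bf_i,\qquad w_i=G_Df_i\ge0 .
\]
Then $|v_i|\le Cr^2$ and $|\nabla v_i|\le Cr$. Moreover, $w_i$ is the orthogonal projection of $v_i$ onto $H^1_0(D)$ in the Dirichlet inner product. Put $\zeta=\min(1,h/\kappa)$. The function $(1-\zeta)v_i$ is continuous, belongs to $H^1(\R^n)$ and vanishes outside $D$, so it belongs to $H^1_0(D)$. By the Poincar\'e inequality for $h\in H^1_0(B^*)$ and \eqref{energy},
\begin{equation}\label{defect}
\|\nabla(v_i-w_i)\|\le\|\nabla(\zeta v_i)\|\le C(\|\nabla h\|+r^{-1}\|h\|)\le C(a\,r^{n+2})^{1/2}.
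\end{equation}

The Green function of $B$ is at least $cr^{2-n}$ on $3Q\times3Q$. Hence
\[
I:=\int f_1w_2=\int f_2w_1=\int f_1v_2-\int\nabla(v_1-w_1)\cdot\nabla(v_2-w_2)\ge(c-Ca)\,r^{n+2}.
\]
We choose $\gamma$ so small that $I\ge cr^{n+2}$ whenever $a\le\gamma$. Lemma \ref{lem:current}, the bound $|\nabla w_i|\le Cr+|\nabla(v_i-w_i)|$ and \eqref{defect} now give
\begin{align*}
\big(\inf_{E_1}p-\sup_{E_2}p\big)\,I&\le\int_Dp\,(f_1w_2-f_2w_1)\\
&\le Cr^2\int_B|\omega|+Cr\,(a\,r^{n+2})^{1/2}\Big(\int_D|\omega|^2W\Big)^{1/2}\le Cr^{n+2}[\omega]_Q .
\end{align*}
This proves \eqref{gap}.

Take $E_2=Q\cap\{p\le c_Q\}$. By \eqref{gap}, for every $\epsilon>0$ the set $3Q\cap\{p>c_Q+o_Q+\epsilon\}$ has measure less than $2^{-n-4}|Q|$. The same holds for $3Q\cap\{p<c_Q-o_Q-\epsilon\}$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

We call $Q$ \emph{thin} if $a_Q\le\gamma$, and \emph{thick} otherwise.

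\begin{lemma}\label{lem:pack}
There is $\gamma'\in(0,\gamma)$, depending only on $n$, such that if $a_Q\le\gamma'$, then the thick dyadic subcubes of $Q$ cover at most half of $Q$.
\end{lemma}

\begin{proof}
Let $v=nh_Q/r_Q^2$, and let $R\subsetneq Q$ be thick. By \eqref{nested}, $t_Q\ge r_Q^2/n$ on $\overline{B_R^*}$, so Lemma \ref{lem:compare} applies to $v$. It shows that $Mv>\gamma$ on $R$. By the weak type $(1,1)$ inequality, the union of these cubes has measure at most $C\gamma^{-1}\int v\le C\gamma^{-1}a_Q|Q|$.
\end{proof}

We call $Q$ \emph{very thin} if $a_Q\le\gamma'$. On all other cubes, a test field is controlled by its gradient. The next lemma is a weighted form of Maz'ya's capacitary Poincar\'e inequality \cite{MazyaBook}. The weight $W_Q$ is what makes it summable over scales.

\begin{lemma}\label{lem:thick}
If $a_Q>\gamma'$ and $\varphi\in C_c^\infty(U)^n$, then $r_Q^{-1}\av{|\varphi|}{B_Q^*}\le C[\nabla\varphi]_Q$.
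\end{lemma}

\begin{proof}
We drop the subscript $Q$ and integrate over $B^*$. Let $\psi=|\varphi|$. We test the equation for $\tau$ with $\psi t\in H^1_0(U\cap B^*)$, test the equation for $t$ with $\psi\tau$, and subtract:
\[
\int\psi h=\int\nabla\psi\cdot(t\nabla\tau-\tau\nabla t)\le Cr^2\int|\nabla\psi||\nabla\tau|+Cr^3\int|\nabla\psi| .
\]
Testing the equation for $\tau$ with $(\tau+\epsilon)^{1/2}-\epsilon^{1/2}$ gives
\[
\int|\nabla\tau|^2(\tau+\epsilon)^{-1/2}\le2\int\tau^{1/2}\le Cr^{n+1}.
\]
By the Cauchy--Schwarz inequality, and letting $\epsilon\to0$,
\[
\int|\nabla\psi||\nabla\tau|\le Cr^{n+1}\av{|\nabla\psi|^2W}{B^*}^{1/2}.
\]
The Poincar\'e inequality in $L^1(B^*)$ and $h\le r^2$ give $\av{\psi}{B^*}\int h\le\int\psi h+Cr^3\int|\nabla\psi|$. Together with \eqref{energy}, these estimates yield
\[
a\,r^{-1}\av{\psi}{B^*}\le C\av{|\nabla\psi|}{B^*}+C\av{|\nabla\psi|^2W}{B^*}^{1/2}.
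\]
The assertion follows because $a>\gamma'$ and $|\nabla\psi|\le|\nabla\varphi|$.
\end{proof}

\section{Cells and the modified Poincar\'e operator}

\subsection{The cells}
Very thin cubes have bounded size, since $a_Q\to a_*$ as $\ell(Q)\to\infty$. We call the maximal very thin cubes the \emph{roots} of the first generation. For a root $T$ we make the following definitions.
\begin{itemize}
\item The \emph{stopping cubes} of $T$ are its maximal thick subcubes.
\item The \emph{tree} $\mathcal T(T)$ consists of the dyadic subcubes of $T$ that are not contained in a stopping cube.
\item The \emph{cell} $\Omega_T$ is $T$ with its stopping cubes removed.
\item The maximal very thin subcubes of the stopping cubes are roots of the next generation.
\end{itemize}

\begin{lemma}\label{lem:cells}
The following statements hold.
\begin{enumerate}
\item[(a)] Every cube in a tree is thin and belongs to only one tree. If $Q\in\mathcal T(T)$ and $Q\subset Q'\subset T$, then $Q'\in\mathcal T(T)$.
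\item[(b)] The parent of a root is not very thin.
\item[(c)] The cells are disjoint, and $|\Omega_T|\ge|T|/2$. The roots form a Carleson family, and so do their parents.
\item[(d)] If $B_P^*\subset U$, then there is a root $T$ such that $P\subset\Omega_T$ and all dyadic subcubes of $P$, including $P$, belong to $\mathcal T(T)$. In particular, the cells cover $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (a) and the disjointness of the cells follow from the construction. Statement (b) follows from maximality, because a stopping cube is not itself very thin. Lemma \ref{lem:pack} gives $|\Omega_T|\ge|T|/2$. Hence $\sum_{T\subset R}|T|\le2|R|$ for every dyadic $R$, and the parents satisfy the same bound with an extra factor $2^n$.

For (d), note that $a_Q=0$ for all $Q\subset P$ by \eqref{nested}. So $P$ lies in a root of the first generation. If $P$ is not in the tree of that root, then it lies in a stopping cube, and hence in a strictly smaller root. This can happen only finitely many times, so $P\in\mathcal T(T)$ for some $T$. Since $P$ has no thick subcubes, it meets no stopping cube of $T$.
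\end{proof}

We can now define the splitting \eqref{split} on $U$. With $f=\nabla p$, we set
\[
\bar p=\sum_Tc_T1_{\Omega_T},\qquad\widetilde{\mathfrak p}f=p-\bar p .
\]
This depends on the choice of $p$ and of the medians. We will not need linearity.

\subsection{Estimates for the splitting}
The next lemma adapts Lerner's local oscillation decomposition \cite{Lerner} to each tree.

\begin{lemma}\label{lem:H}
There is a function $H\ge0$ with $\|H\|\le C\|\omega\|$ such that, for every root $T$,
\[
o_T\le\inf_TH,\qquad|c_Q-c_T|\le\inf_QH\quad\text{for all }Q\in\mathcal T(T).
\]
\end{lemma}

\begin{proof}
We select \emph{principal cubes} in $\mathcal T(T)$, starting with $T$. The successors of a principal cube $S$ are the maximal cubes $R\in\mathcal T(T)$ with
\[
R\subsetneq S,\qquad|R\cap Z_S|>2^{-n-2}|R| ,
\]
and they are again principal. By Lemma \ref{lem:thin}, they cover at most half of $S$. Hence the principal cubes of one tree that lie in a given dyadic cube $R$ have total measure at most $2|R|$.

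Let $\mathcal S$ be the family of the principal cubes of all trees, and fix a dyadic cube $R$. The trees with root $T\subset R$ contribute at most $2\sum_{T\subset R}|T|\le4|R|$ to the sum $\sum_{S\in\mathcal S,\,S\subset R}|S|$. Any other tree with a cube inside $R$ contains $R$ itself, so there is at most one such tree by Lemma \ref{lem:cells}(a). Thus $\mathcal S$ is Carleson. We put
\[
H=\sum_{S\in\mathcal S}o_S1_S .
\]
Then $o_T\le\inf_TH$, and $\|H\|\le C\|\omega\|$ by \eqref{carleson} and Lemma \ref{lem:sum}.

Let $Q\in\mathcal T(T)$ with $Q\ne T$, and let $S$ be the smallest principal cube of this tree that strictly contains $Q$. The parent $\widehat Q$ is not contained in a successor of $S$. Therefore $|\widehat Q\cap Z_S|\le2^{-n-2}|\widehat Q|$; for $\widehat Q=S$ this is Lemma \ref{lem:thin}. It follows that $|Q\cap Z_S|\le|Q|/4$. So $|p-c_S|\le o_S$ on more than half of $Q$, and hence $|c_Q-c_S|\le o_S$. Repeating the argument with $S$ in place of $Q$ until we reach $T$, we obtain
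\[
|c_Q-c_T|\le\sum_{S\in\mathcal S,\ S\supset Q}o_S\le\inf_QH .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:split}
We have $\|\widetilde{\mathfrak p}f\|_{L^2(U)}\le C\|\omega\|$. Moreover, for every $1$-Lipschitz function $\Theta:\R\to\R$ and every $\varphi\in C_c^\infty(U)^n$,
\begin{equation}\label{jumps}
\Big|\int\Theta(\bar p)\div\varphi\Big|\le C\|\omega\|\,\|\nabla\varphi\| .
\end{equation}
\end{theorem}

\begin{proof}
Let $x\in U\cap\Omega_T$. All small dyadic cubes $Q\ni x$ belong to $\mathcal T(T)$, and $c_Q\to p(x)$ by continuity. Lemma \ref{lem:H} gives $|p(x)-c_T|\le H(x)$, which proves the first assertion.

For the second, choose a dyadic side length so small that $B_P^*\subset U$ for every cube $P$ of that size whose closure meets $\supp\varphi$. By Lemma \ref{lem:cells}(d), $\bar p$ is constant on each of these finitely many cubes. The divergence theorem gives
\begin{equation}\label{faces}
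\Big|\int\Theta(\bar p)\div\varphi\Big|\le\sum_\sigma\big|\bar p|_P-\bar p|_{P'}\big|\int_\sigma|\varphi| ,
\end{equation}
where $\sigma$ runs over the faces of this grid that meet $\supp\varphi$, and $P,P'$ are the two cubes that share $\sigma$.

Consider a face with $P\subset\Omega_T$ and $P'\subset\Omega_{T'}$, where $T\ne T'$ and $\ell(T)\le\ell(T')$. Let $Q'$ be the dyadic cube containing $P'$ with $\ell(Q')=\ell(T)$. By Lemma \ref{lem:cells}(a), $Q'\in\mathcal T(T')$ and $Q'\ne T$. Hence $T$ and $Q'$ are adjacent, $\sigma\subset\partial T$, and $Q'\subset3T$. Since $|Z_T|<|Q'|/2$, we have $|c_{Q'}-c_T|\le o_T$. By Lemma \ref{lem:H},
\[
|c_T-c_{T'}|\le o_T+|c_{Q'}-c_{T'}|\le\inf_TH+\inf_{Q'}H\le C\av{H}{B_T^*}.
\]
We assign the face $\sigma$ to the root $T$. The right-hand side of \eqref{faces} is then at most
\[
C\sum_T\av{H}{B_T^*}\int_{\partial T}|\varphi| .
\]
The parent $\widehat T$ is not very thin. The trace inequality in $W^{1,1}(T)$ and Lemma \ref{lem:thick} therefore give
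\[
\int_{\partial T}|\varphi|\le C\int_T\big(\ell(T)^{-1}|\varphi|+|\nabla\varphi|\big)\le C|T|\,[\nabla\varphi]_{\widehat T}.
\]
By Lemma \ref{lem:cells}(c), \eqref{carleson} and Lemma \ref{lem:sum}, we conclude that
\[
\Big|\int\Theta(\bar p)\div\varphi\Big|
\le C\Big(\sum_T|T|\av{H}{B_T^*}^2\Big)^{1/2}\Big(\sum_T|T|\,[\nabla\varphi]_{\widehat T}^2\Big)^{1/2}
\le C\|H\|\,\|\nabla\varphi\| .
\]
Since $\|H\|\le C\|\omega\|$, this is \eqref{jumps}.
\end{proof}

\section{Truncation of the pressure and exactness}

We now return to an arbitrary open set $\Omega\subset\R^n$, which need not be bounded or connected. The space $H^{-1}(\Omega)^n$ carries the norm dual to the full $H^1$ norm.

\begin{theorem}\label{thm:trunc}
Let $p\in L^2_{\rm loc}(\Omega)$, and let $\Theta:\R\to\R$ be $1$-Lipschitz. Then, with $C$ depending only on $n$,
\begin{align}
N_\Omega(\Theta(p))&\le CN_\Omega(p),\label{hom}\\
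\|\nabla\Theta(p)\|_{H^{-1}(\Omega)}&\le C\|\nabla p\|_{H^{-1}(\Omega)}.\label{inhom}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $N_\Omega(p)<\infty$ in \eqref{hom}. Take $p_0$ and $\omega$ from Lemma \ref{lem:skew}, and let $q=p-p_0$. Given $\varphi\in C_c^\infty(\Omega)^n$, choose a set $U$ as in Section 2 with $\supp\varphi\subset U$ and $\overline U\subset\Omega$. Since $q$ is harmonic in $\Omega$, it is bounded and continuous on $U$, and it satisfies \eqref{eq:p}. Let $\bar q$ be the piecewise constant function constructed from $q$ in Section 4. On $U$ we have
\[
|\Theta(p)-\Theta(\bar q)|\le|p_0|+|q-\bar q| .
\]
Theorem \ref{thm:split} now gives
\[
\Big|\int\Theta(p)\div\varphi\Big|\le C(\|p_0\|+\|\omega\|)\|\nabla\varphi\|\le CN_\Omega(p)\|\nabla\varphi\| ,
\]
which proves \eqref{hom}.

For \eqref{inhom}, let $\Omega'=\Omega\setminus\{x_1\in\mathbb Z\}$ and $\Omega''=\Omega\setminus\{x_1\in\mathbb Z+\frac12\}$. Test fields on either set satisfy $\|\varphi\|\le\|\nabla\varphi\|$. Hence
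\[
N_{\Omega'}(p)+N_{\Omega''}(p)\le C\|\nabla p\|_{H^{-1}(\Omega)} .
\]
Fix a smooth $1$-periodic function $\chi(x_1)$ that equals $0$ near $\mathbb Z$ and $1$ near $\mathbb Z+\frac12$. Any $\varphi\in C_c^\infty(\Omega)^n$ is the sum of $\chi\varphi\in C_c^\infty(\Omega')^n$ and $(1-\chi)\varphi\in C_c^\infty(\Omega'')^n$. Both terms have gradients bounded in $L^2$ by $C\|\varphi\|_{H^1}$. Applying \eqref{hom} on $\Omega'$ and on $\Omega''$ gives \eqref{inhom}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $u\in\widehat V(\Omega)$ satisfy
\begin{equation}\label{decay}
\liminf_{R\to\infty}\frac1R\int_{R<|x|<2R}|u|=0 .
\end{equation}
Then $u\in V(\Omega)$. Consequently, $V(\Omega)=\widehat V(\Omega)$ whenever \eqref{growth} holds. This includes every bounded open set, every open set of finite measure, and every open subset of $\R^2$.
\end{theorem}

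\begin{proof}
By the Hahn--Banach theorem, it suffices to show that $\langle f,u\rangle=0$ for every $f\in H^{-1}(\Omega)^n$ that vanishes on $\mathcal V(\Omega)$. By de Rham's theorem, $f=\nabla p$ with $p\in L^2_{\rm loc}(\Omega)$. Let
\[
p_m=\max(-m,\min(p,m)).
\]
By \eqref{inhom}, the sequence $\nabla p_m$ is bounded in $H^{-1}(\Omega)^n$. It converges to $f$ on $C_c^\infty(\Omega)^n$, and hence on all of $H^1_0(\Omega)^n$. So it is enough to prove that $\langle\nabla p_m,u\rangle=0$ for each $m$.

Let $\eta_R$ be a smooth cutoff function that equals $1$ on $B(0,R)$, vanishes outside $B(0,2R)$, and satisfies $0\le\eta_R\le1$ and $|\nabla\eta_R|\le C/R$. Then $\eta_Ru\to u$ in $H^1_0(\Omega)^n$. The function $p_m$ is square integrable on bounded sets, and $\div u=0$. Therefore
\[
|\langle\nabla p_m,\eta_Ru\rangle|=\Big|\int_\Omega p_m\,u\cdot\nabla\eta_R\Big|\le\frac{Cm}R\int_{R<|x|<2R}|u| .
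\]
By \eqref{decay}, the right-hand side tends to zero along a sequence $R\to\infty$. This proves the first assertion.

For any $u\in\widehat V(\Omega)$ we have
\[
\frac1R\int_{R<|x|<2R}|u|\le\frac{|\Omega\cap B(0,2R)|^{1/2}}R\,\|u\|_{L^2(|x|>R)} .
\]
Thus \eqref{growth} implies \eqref{decay}.
\end{proof}

\begin{remark}
For $n\ge3$, the exponent in \eqref{growth} is sharp, as the classical examples with outlets show \cite{Heywood,LS}. Let $\frac1{n-1}<\alpha\le1$, $g=(1+x_n^2)^{\alpha/2}$ and $\Omega=\{|x'|<g\}$. Take $\theta\in C_c^\infty(\{|x'|<1\})$ with integral $1$. The field
\[
u=g^{1-n}\,\theta(x'/g)\,(g'x'/g,\,1)
\]
belongs to $\widehat V(\Omega)$, because $\int_\R g^{1-n}\,dx_n<\infty$. Its flux through $\{x_n=0\}$ is $1$, whereas this flux vanishes on $V(\Omega)$. The volume of $\Omega\cap B(0,R)$ grows like $R^{1+(n-1)\alpha}$, and this exponent can be arbitrarily close to $2$.
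\end{remark}

\begin{remark}
The analogue of Theorem \ref{thm:main} for curl-free fields is false. Whitney \cite{Whitney} constructed a function $\psi\in C^2(\R^3)$ that is not constant on an arc $\Gamma$ of critical points. We may assume that $\psi$ has compact support in a ball $B\supset\Gamma$. Then $\nabla\psi\in H^1_0(B\setminus\Gamma)^3$. Every curl-free field in $C_c^\infty(B\setminus\Gamma)^3$ has a potential in $C_c^\infty(B)$ that is constant on $\Gamma$. Convergence of such fields in $H^1$ implies uniform convergence of their potentials, so they cannot approximate $\nabla\psi$.
\end{remark}

\section{Application to the Stokes problem}

Let $\Omega$ be a bounded open set and $g\in H^{-1}(\Omega)^n$. We seek $u\in H^1_0(\Omega)^n$ and $p\in L^2_{\rm loc}(\Omega)$ such that
\begin{equation}\label{stokes}
-\Delta u+\nabla p=g,\qquad\div u=0\qquad\text{in }\Omega
\end{equation}
in the sense of distributions. There are two standard ways to approximate this problem.

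The first uses exactly divergence-free fields. Let $V_k\subset V(\Omega)$ be closed subspaces whose distance to each element of $\mathcal V(\Omega)$ tends to zero. An example is $V_k=V(\Omega_k)$ for polyhedra $\Omega_k$ increasing to $\Omega$. Define $u_k\in V_k$ by
\[
(\nabla u_k,\nabla v)=\langle g,v\rangle\qquad\text{for all }v\in V_k .
\]
The second penalizes the constraint. For $\lambda>0$, define $u^\lambda\in H^1_0(\Omega)^n$ by
\[
(\nabla u^\lambda,\nabla v)+\lambda(\div u^\lambda,\div v)=\langle g,v\rangle\qquad\text{for all }v\in H^1_0(\Omega)^n .
\]
The first method leads to a solution in $V(\Omega)$ and the second to a solution in $\widehat V(\Omega)$. We can now identify the two limits.

\begin{corollary}\label{cor:stokes}
On every bounded open set, problem \eqref{stokes} has a solution, and its velocity $u$ is unique. Moreover, $u_k\to u$ as $k\to\infty$ and $u^\lambda\to u$ as $\lambda\to\infty$, both in $H^1_0(\Omega)^n$.
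\end{corollary}

\begin{proof}
By de Rham's theorem, a field $u\in\widehat V(\Omega)$ solves \eqref{stokes} for some $p$ if and only if $(\nabla u,\nabla v)=\langle g,v\rangle$ for all $v\in\mathcal V(\Omega)$. By Theorem \ref{thm:main}, this is equivalent to the same identity for all $v\in\widehat V(\Omega)$. The Lax--Milgram lemma gives existence and uniqueness, and C\'ea's lemma gives $u_k\to u$.

The fields $u^\lambda$ are bounded in $H^1_0(\Omega)^n$, and $\div u^\lambda\to0$ in $L^2$. Every weak limit lies in $\widehat V(\Omega)$ and satisfies the identity above, so it equals $u$. The convergence is strong because $\|\nabla u^\lambda\|^2\le\langle g,u^\lambda\rangle\to\langle g,u\rangle=\|\nabla u\|^2$.
\end{proof}

\section{Conclusion}

We have proved that the complex \eqref{complex} is exact on every bounded open set, in every dimension $n\ge2$. A modified Poincar\'e operator reduces a pressure gradient to a square-integrable potential and constant jumps between cells. This gives a truncation inequality whose constant does not depend on the domain. As a result, the spaces $V$ and $\widehat V$ can differ only because of the behavior of fields at infinity, however rough the boundary may be.

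Our argument is restricted to $H^1$, since Lemma \ref{lem:current} relies on the Laplacian. We do not address the corresponding question in $W^{m,q}_0$ for other values of $m$ and $q$, which is studied in the plane in \cite{DW}.

\end{document}
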